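\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Einstein four-manifolds of almost maximal diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed Riemannian $4$-manifold with $\Ric=3g$ has diameter at most $\pi$ and
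first eigenvalue at least $4$, and equality in either case characterizes the
round sphere. We show that neither extreme value is isolated: for all large
$k$ there are such metrics on the connected sum of $k$ copies of
$S^2\times S^2$, with diameter tending to $\pi$ and first eigenvalue tending
to $4$. They resolve the orbifolds $S^4/\Z_{k-1}$ using Gibbons--Hawking
metrics with $k$ centres on a circle. The usual obstruction to such a
resolution is cancelled by one further centre of the opposite orientation.
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to construct closed Einstein $4$-manifolds which
are as nearly extremal as one pleases in the theorems of Myers and
Lichnerowicz. If $\Ric\geq(n-1)g$ on a closed $n$-manifold, these theorems say
that $\diam\leq\pi$ and that the first nonzero eigenvalue of the Laplacian
satisfies $\lambda_1\geq n$. By Cheng~\cite{Ch} and Obata~\cite{Ob}, equality
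in either holds only for the round sphere.

For Einstein metrics one may ask whether there is a gap next to these extreme
values. There is a gap for the volume, in every dimension~\cite{An2}. For the
diameter and the eigenvalue there is one when $n\leq3$, since the curvature is
then constant, and there is none when $5\leq n\leq9$, since B\"ohm's Einstein
metrics on spheres converge to spherical suspensions~\cite{Bo}. In dimension
four Anderson~\cite{An1} found metrics of almost maximal diameter on manifolds
other than the sphere, but they satisfy only the inequality $\Ric\geq3g$. To
our knowledge the Einstein case has remained open, and we settle it here.

\begin{thm}\label{main}
For every sufficiently large $k$, the connected sum $M_k$ of $k$ copies of
$S^2\times S^2$ carries a smooth metric $g_k$, invariant under a circle
action, with $\Ric(g_k)=3g_k$. As $k\to\infty$:
\begin{enumerate}
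\item $\diam(g_k)\to\pi$ and $\lambda_1(g_k)\to4$;
\item $k\Vol(g_k)\to8\pi^2/3$, and $(M_k,g_k)$ converges in the
Gromov--Hausdorff sense to the spherical suspension of the $2$-sphere of
radius $1/2$.
\end{enumerate}
\end{thm}

Positive Einstein metrics on $M_k$ were found only recently, by
Ozuch~\cite{Oz2} and Chu--Stern~\cite{CS}; see also the work of
Li--Sun~\cite{LS} on toric Einstein metrics. Ozuch's metrics collapse to a
$2$-dimensional disc, so for large $k$ they are different from ours.

Three points about the construction call for comment. First, the obvious
approach fails. One would like to resolve the two singular points of
$S^4/\Z_{k-1}$ by small hyperk\"ahler ALE spaces, but this is
obstructed~\cite{Bi,Oz1}: the curvature of the sphere exerts a force of
definite sign on the scale of the bubble.

Second, there is a small force of the opposite sign. We take the
Gibbons--Hawking space~\cite{GH} with $k$ centres equally spaced on a circle,
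and insert a Taub--NUT metric \emph{of the reverse orientation} in the middle.
The result is Ricci-flat up to an error of order $1/k$, and this error
balances a sectional curvature $\mu$ when $\mu$ is close to $1/k$.

Third, $1/k$ is the only small parameter, so the linear analysis has to be
carried out on a family of collapsing spaces of unbounded topology. This is
possible because the linearity of the Gibbons--Hawking Ansatz has a
counterpart for the linearized Einstein equation, which reduces to a
triangular system of Poisson equations on $\R^3$.

We derive this system in section~\ref{gh}. The ring of centres is studied in
section~\ref{ring}, and the approximate Einstein metric is defined in
section~\ref{rev}. In sections~\ref{lin} and~\ref{glue} we solve the gauged
Einstein equation up to a single number $F$. We compute $F$ in
section~\ref{bal} and complete the proof in section~\ref{fin}.

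Several ingredients come from earlier work. The tensor which detects the
obstruction is that of Biquard--Hein~\cite{BH} and
Ozuch~\cite[section~8]{Oz1}. The gluing of ALF spaces into a collapsing
Gibbons--Hawking metric follows Foscolo~\cite{Fo}, and the interaction of
oppositely oriented hyperk\"ahler bubbles was studied by
Brendle--Kapouleas~\cite{BK}. We also use DeTurck's gauge~\cite{DT} and the
Bianchi identity in the manner of Schoen's Pohozaev identity~\cite{Sc}.

\section{Circle bundles and the Gibbons--Hawking Ansatz}\label{gh}

Throughout, $\eps=1/k$. The symbols $\nabla,\Delta,\divg,\curl,*$ refer to
Euclidean $\R^3$, on which we identify vectors and $1$-forms and put $r=|x|$.
We write $Nf=(4\pi r)^{-1}*f$ for the Newtonian potential, and $D$ for the
Levi-Civita connection of a $4$-manifold.

Let $H>0$ be a function and $B$ a divergence-free vector field on the
complement of finitely many points of $\R^3$, called \emph{centres}, such that
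the flux of $B$ around each centre lies in $4\pi\eps\Z$. There is a circle
bundle with a connection form $\theta$, of period $4\pi\eps$ on the fibres,
such that $d\theta=*B$. We set
\begin{equation*}
g[H,B]=H|dx|^2+H^{-1}\theta^2 .
\end{equation*}
For any invariant metric, $d\nu$ denotes the volume measure divided by
$4\pi\eps$. For $g[H,B]$ it is $H\,d^3x$, and the Laplacian on invariant
functions is $H^{-1}\Delta$.

If $B=\pm\nabla H$ the metric is hyperk\"ahler~\cite{GH}, with orientation
depending on the sign. If moreover $H-\eps/|x-p|$ is smooth near a centre $p$,
the metric extends smoothly over one point above $p$, in coordinates
$y\in\R^4$ with $|y|^2=4\eps|x-p|$ in which $x-p$ is a multiple of the Hopf
map. The potential $H=1+\eps/r$ gives the Taub--NUT metric, and $H=j\eps/r$
gives the flat cone $\R^4/\Z_j$, with $|y|^2=4j\eps r$.

\begin{lemma}\label{scal}
Put $C=B-\nabla H$. The scalar curvature of $g[H,B]$ satisfies
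\begin{equation*}
H\scal=\divg\frac CH-\frac{|C|^2}{2H^2}.
\end{equation*}
\end{lemma}
\begin{proof}
The base metric $H|dx|^2$ has scalar curvature
$H^{-1}(-2\Delta\log H-\frac12|\nabla\log H|^2)$. The varying length of the
fibres contributes $H^{-1}\Delta\log H$, and the curvature of $\theta$
contributes $-\frac12H^{-3}|B|^2$. Hence
$H\scal=-\Delta H/H+(|\nabla H|^2-|B|^2)/2H^2$. This is the stated formula,
because $\divg C=-\Delta H$.
\end{proof}

Now let $V$ be harmonic and $g=g[V,\nabla V]$. We orient the manifold so that
the parallel forms $\omega_a=\theta\wedge dx^a-V{*dx^a}$ are selfdual. The
invariant antiselfdual forms are then $\hat\varphi=\theta\wedge\varphi+V{*\varphi}$
for vector fields $\varphi$ on $\R^3$. Composing $2$-forms as endomorphisms,
we can write any invariant symmetric $2$-tensor uniquely as
\begin{equation}\label{comp}
fg+\sum_{a=1}^3\omega_a\circ\hat\varphi^a .
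\end{equation}
The Lichnerowicz Laplacian $L=D^*D-2\mathring R$ acts on $f$ as
$-V^{-1}\Delta$, and on each $\hat\varphi^a$ as the Hodge Laplacian~\cite{HP}.
Since
\begin{equation*}
d\hat\varphi=V^{-1}\divg(V^2\varphi)\,d^3x-\theta\wedge{*\curl\varphi},
\end{equation*}
we have $|d\hat\varphi|^2d\nu=\bigl(|\curl\varphi|^2+V^{-4}(\divg V^2\varphi)^2\bigr)d^3x$.
The Hodge Laplacian is therefore $\varphi\mapsto V^{-1}P\varphi$, where
\begin{equation*}
P\varphi=\curl\curl\varphi-V^2\nabla\bigl(V^{-4}\divg(V^2\varphi)\bigr).
\end{equation*}

\begin{lemma}\label{tri}
Suppose that, away from the centres,
\begin{equation}\label{poisson}
-\Delta u=\divg\psi+\nabla\log V\cdot\psi,\qquad
-\Delta A=V\psi-2u\nabla V,\qquad
-\Delta\chi=2\nabla V\cdot A .
\end{equation}
Then $\divg A-Vu$ is harmonic there. If it vanishes, then
$\varphi=A+\nabla(\chi/V)$ satisfies $P\varphi=V\psi$.
\end{lemma}
\begin{proof}
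We have $\Delta(Vu)=-\divg(V\psi)+2\divg(u\nabla V)=\Delta\divg A$. If
$\divg A=Vu$, then
\begin{align*}
\curl\curl\varphi&=V\psi-2u\nabla V+\nabla(Vu)=V\psi+V^2\nabla(u/V),\\
\divg(V^2\varphi)&=V^3u+2V\nabla V\cdot A+V\Delta\chi=V^3u.\qedhere
\end{align*}
\end{proof}

\section{A ring of centres}\label{ring}

Let $p_j=(\cos 2\pi j/k,\sin2\pi j/k,0)$ for $j\in\Z_k$, and define
\begin{equation*}
V=\eps\sum_j\frac1{|x-p_j|},\qquad Z=\eps\sum_j|x-p_j|,\qquad
g_V=g[V,\nabla V].
\end{equation*}
Let $\Gamma\subset\mathrm O(3)$ be the full symmetry group of the polygon
$\{p_j\}$. It fixes no nonzero vector. If $H$ and $B$ are $\Gamma$-invariant,
each $\gamma\in\Gamma$ lifts to an isometry of $g[H,B]$ sending $\theta$ to
$(\det\gamma)\theta$, because the complement of the centres is simply
connected. From now on, \emph{invariant} means invariant under these lifts as
well as under the circle.

We need some notation for estimates. We write $a\lesssim b$ if
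$a\leq C(\log k)^Cb$ for a constant $C$ independent of $k$. Such logarithmic
losses will be harmless, as all our gains are powers of $\eps$. Let $\rho$ be
the distance from $x$ to the unit circle containing the $p_j$, and $\xi$ the
distance to the nearest $p_j$. Put
\begin{equation*}
\sigma=\rho+\eps,\qquad \ell=\min(r+\eps,\sigma),\qquad s=\ell/\sqrt{1+r}.
\end{equation*}
Thus $\ell$ is the local length scale in $\R^3$ and $s$ is the corresponding
scale in four dimensions. For a tensor $T$, the notation $T=\cO(f)$ means that
$s^j|D^jT|\lesssim f$ for each $j$. For a number it means $|T|\lesssim f$.

Since $\sum p_j=0$, we have the following expansions, uniformly in $k$ and
with the corresponding bounds on derivatives:
\begin{equation}\label{expand}
\begin{aligned}
V&=1+O(r^2),&Z&=1+O(r^2)&&(r\leq\tfrac12),\\
V&=r^{-1}+O(r^{-3}),&Z&=r+O(r^{-1})&&(r\geq2).
\end{aligned}
\end{equation}
Suppose next that $\rho\leq\frac12$ and that $p_j$ is the nearest centre. Then
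$\xi\leq C\sigma$, and $|x-p_{j+l}|\geq c(\sigma+|l|\eps)$ for $0<|l|\leq k/2$.
Summing over $l$ gives
\begin{equation}\label{near}
V=\eps/\xi+v\geq c,\qquad 0<v\leq C\log k,\qquad
|\nabla^iv|\leq C_i\,\sigma^{-i}\quad(i\geq1).
\end{equation}
Also $|\nabla Z|\leq1$ and $|\nabla^2Z|\leq CV$. The function $Z-\eps\xi$ has
Hessian at most $Cv$, and its gradient at $p_j$ is $zp_j$, where
$z=\eps\sum_{l=1}^{k-1}\sin(\pi l/k)\to2/\pi$. Hence
\begin{equation}\label{gradZ}
|\nabla Z-zp_j|\lesssim\sigma .
\end{equation}

The curvature of $g_V$ is $\cO(s^{-2})$. For $\xi\geq\eps$ this follows
from~\eqref{expand} and~\eqref{near}. For $\xi\leq\eps$ put $t=v\xi/\eps$, so
that
\begin{equation*}
g_V=(1+t)\Bigl(\frac\eps\xi|dx|^2+\frac\xi\eps\theta^2\Bigr)
-\frac{v(2+t)}{1+t}\Bigl(\frac\xi\eps\,\theta\Bigr)^2 .
\end{equation*}
Here $\theta$ is the Hopf connection plus a primitive of $*dv$. In the
coordinates $y/\eps$, the coefficients of $\eps^{-2}g_V$ and of its inverse
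are therefore smooth, and all their derivatives are $\lesssim1$. In the same
way $Z$ is smooth on the $4$-manifold, and $DZ=\cO(1)$ for $\rho\leq\frac12$.

The next proposition describes the tensor of~\cite{BH,Oz1}, which represents a
change of scale of $g_V$. We put
\begin{equation*}
f_a=\eps\sum_j\frac{p_j^a}{|x-p_j|}=x^aV-\partial_aZ .
\end{equation*}

\begin{prop}\label{o}
Let $o=D^2Z-\frac12g_V$.
\begin{enumerate}
\item The tensor $o$ is trace-free and divergence-free, and $Lo=0$. It is
$\cO(1/\sigma)$ for $r\leq2$ and $\cO(r^{-2})$ for $r\geq2$.
\item Up to a universal nonzero factor, the components~\eqref{comp} of $o$ are
$\nabla(f_a/V)$.
\item $\int|o|^2d\nu=2\pi$.
\item There is a smooth invariant tensor $\tau=\cO(1/\eps)$, supported in
$\{\xi\leq\eps\}$, with $\int\ip{\tau,o}d\nu=1$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Since $\Delta Z=2V$, the function $Z$ has Laplacian $2$ for $g_V$. The
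first assertions follow because $g_V$ is Ricci-flat. The bounds follow from
the estimates above, since $o=0$ when $V=1/r$ and $Z=r$.

(ii) The $a$th component of $o$ is a fixed multiple of the antiselfdual part
of $dd^c_aZ$, where $d^c_a$ refers to the $a$th complex structure. With the
normalization $dd^c_a|y|^2=4\omega_a$ on $\R^4$, this part is
$dd^c_aZ-\omega_a$. Let $K$ be the vertical field with $\theta(K)=1$. Then
$\iota_K\omega_a=dx^a$ and $d^c_aZ(K)=-\partial_aZ/V$, so Cartan's formula
gives $\iota_K(dd^c_aZ-\omega_a)=d(\partial_aZ/V-x^a)=-d(f_a/V)$. Finally,
$\iota_K\hat\varphi=\varphi$.

(iii) By Bochner's formula, $V|o|^2=\frac12\Delta(|\nabla Z|^2/V-Z)$. Let $q$
be the mean over $j$ of $(x\cdot p_j/r)^2$. Then
\begin{equation*}
Z=r+\frac{1-q}{2r}+O(r^{-2}),\qquad V=\frac1r+\frac{3q-1}{2r^3}+O(r^{-4}),
\end{equation*}
so $|\nabla Z|^2/V-Z=-1/r+O(r^{-2})$. This function is smooth on the
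$4$-manifold, and the divergence theorem gives the result.

(iv) If $e_0$ is the unit vertical vector, then
$o(e_0,e_0)=-\frac12-\nabla V\cdot\nabla Z/2V^2$. Fix $c>0$ small and consider
the ball of radius $c\eps/4$ about $(1+c\eps)p_j$. By~\eqref{near}
and~\eqref{gradZ} the term $\eps/\xi$ dominates $\nabla V\cdot\nabla Z$ there,
and $o(e_0,e_0)\gtrsim1/\eps$. The $k$ balls have total volume comparable to
$\eps^2$. We take for $\tau$ a suitable multiple of $e^0\otimes e^0$ times an
invariant sum of bump functions on them.
\end{proof}

\section{The reversed centre}\label{rev}

Fix a function $a$ and a divergence-free vector field $b$ on
$\R^3\smallsetminus\{0\}$, independent of $k$ and invariant under all
symmetries of the unit circle, such that
\begin{equation*}
(a,b)=\begin{cases}
\bigl(1/r,\,-\nabla(1/r)\bigr)& r\leq\frac14,\\
(0,0)&\rho\leq\frac14,\\
\bigl(-1/r,\,-\nabla(1/r)\bigr)& r\geq2.
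\end{cases}
\end{equation*}
Such a $b$ exists because $\nabla(1/r)$ is a curl on the solid torus
$\rho<\frac12$. We start from
\begin{equation*}
H=V+\eps a,\qquad B=\nabla V+\eps b,
\end{equation*}
and make two small changes. Near $0$, write $V=1+v_0$ and
$\nabla v_0=\curl A_0$ with $v_0,A_0=O(r^2)$. We cut off $v_0$ and $A_0$ in
$\eps\leq r\leq2\eps$, so that they vanish for $r\leq\eps$. Near infinity,
write $V=1/r+v_\infty$ and $\nabla v_\infty=\curl A_\infty$ with
$v_\infty,A_\infty=O(r^{-3})$. We cut these off in
$\eps^{-3/4}\leq r\leq2\eps^{-3/4}$, so that they vanish beyond. Both changes
can be made invariantly.

Let $g_\eps=g[H,B]$ be the resulting smooth metric. It is the Taub--NUT metric
with $B=-\nabla H$ for $r\leq\eps$, it is $g_V$ for $\rho\leq\frac14$, and it
is the flat metric on $\R^4/\Z_{k-1}$ for $r\geq2\eps^{-3/4}$. Using radial
cutoffs again, choose an invariant function $Z_\eps$ with
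\begin{equation*}
Z_\eps=\begin{cases}1&r\leq\eps,\\ Z&2\eps\leq r\leq\frac32,\\
Z-\eps r&2\leq r\leq\eps^{-3/4},\\ (1-\eps)r&r\geq2\eps^{-3/4}.\end{cases}
\end{equation*}

To compare two metrics $g[H,B]$ and $g[H',B']$, possibly on different bundles,
we identify invariant tensors through their components in the orthonormal
coframes $H^{-1/2}\theta$, $H^{1/2}dx^i$. The structure functions of such a
coframe are linear in $\nabla H/H^{3/2}$ and $B/H^{3/2}$. So if
$H'/H-1$ and $\ell(B'-B)/H$ are $\cO(\eta)$, the two Levi-Civita connections
differ by $\cO(\eta/s)$. We then say that the metrics \emph{agree to order}
$\eta$. Near a centre we shall only compare metrics which coincide there.

In this sense $g_\eps$ agrees
\begin{itemize}
\item with the Taub--NUT metric to order $r^2$, for $r\leq\frac14$;
\item with $g_V$ to order $\eps+\eps/r$, for $\eps\leq r\leq2\eps^{-3/4}$;
\item with the flat cone $\R^4/\Z_{k-1}$ to order $r^{-2}$, for $r\geq2$.
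\end{itemize}

\begin{lemma}\label{defect}
The Ricci tensor of $g_\eps$ is $\cO(\eps/r)$ on
$\{\eps\leq r\leq2,\ \rho\geq\frac14\}$, is $\cO(r^{-3})$ on
$\{\eps^{-3/4}\leq r\leq2\eps^{-3/4}\}$, and vanishes elsewhere. Moreover
\begin{equation*}
\int_{r\leq2}\scal(g_\eps)\,d\nu=-8\pi\eps+\cO(\eps^2).
\end{equation*}
\end{lemma}
\begin{proof}
The bounds follow from the comparisons above, except on
$2\eps\leq r\leq\frac14$. There, consider the metrics with
$H=1+tv_0+t'\eps/r$ and $B=t\nabla v_0-t'\nabla(\eps/r)$, for
$t,t'\in[0,1]$. They are Ricci-flat when $tt'=0$, and
$\partial_t\partial_{t'}\Ric=\cO(r^2\cdot(\eps/r)\cdot r^{-2})$. Integrating
in $t$ and $t'$ gives the bound.

For the integral we use Lemma~\ref{scal}. The field $C$ vanishes near the ring
and at $r=2$, and $C/H=O(1/r)$ near $0$, so the divergence term contributes
nothing. We have $C=O(\eps)$ for $r\geq\frac14$. For $r\leq\frac14$ we have
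$H=1+\eps/r+O(r^2)$ and $C=2\eps x/r^3$, apart from an error $O(\eps)$ on
$\eps\leq r\leq2\eps$. The integral is therefore
\begin{equation*}
-8\pi\eps^2\int_0^{1/4}\frac{dr}{(r+\eps)^2}+O(\eps^2)=-8\pi\eps+O(\eps^2).
\qedhere
\end{equation*}
\end{proof}

Now let $\mu\in[\eps/2,2\eps]$, and put
\begin{equation*}
\Omega=1+\mu Z_\eps,\qquad \hat g=\Omega^{-2}g_\eps .
\end{equation*}
For $r\geq2\eps^{-3/4}$ we have $Z_\eps=|y|^2/4$, so $\hat g$ is the metric of
constant curvature $\mu$ on $S^4/\Z_{k-1}$ in stereographic coordinates. The
equator is $\{\mu Z_\eps=1\}$. We define $(M,\hat g)$ to be the double of the
region $\{\mu Z_\eps\leq1\}$. It is a smooth closed Riemannian manifold.
Invariant tensors on $M$ are required to be invariant under the reflection in
the equator too, so we may work on one half, where $1\leq\Omega\leq2$ and
$r\leq3/\eps$.

For any metric $g$ on this half, the formula for a conformal change gives
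\begin{equation}\label{conf}
\begin{gathered}
\Ric(\Omega^{-2}g)-3\mu\Omega^{-2}g=\Ric(g)+S(g),\\
S(g)=\frac\mu\Omega\bigl(2o_g+(\tr o_g)g\bigr)
+\frac{3\mu^2}{\Omega^2}\bigl(Z_\eps-|dZ_\eps|_g^2\bigr)g,\qquad
o_g=D^2Z_\eps-\tfrac12g .
\end{gathered}
\end{equation}
We write $o_\eps$ for $o_{g_\eps}$. It satisfies the bounds of
Proposition~\ref{o}(i), and $Z_\eps-|dZ_\eps|^2=\cO((1+r)^{-1})$ for $g_\eps$.

\section{The linearized equation}\label{lin}

Fix $\alpha\in(0,1)$. For $\delta\in(0,1)$ put $w=(r+\eps)^{-\delta}$. The
functions $w$ and $s$ vary by bounded factors on geodesic balls of radius
$cs$, for a small constant $c$. Let $\|h\|_\delta$ be the supremum, over all
points, of $w^{-1}$ times the scale-invariant $C^{2,\alpha}$ norm of $h$ at
scale $cs$. H\"older quotients are formed by parallel transport along
geodesics. Let $\|\psi\|'_\delta$ be defined in the same way, using $s^2w^{-1}$
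and the $C^{0,\alpha}$ norm.

We use these norms on $M$ and for $g_V$. We also use them on Taub--NUT space,
with $s=\ell=r+\eps$, and on $S^4/\Z_{k-1}$, with $s=\sqrt r$ and
$w=r^{-\delta}$. In each case the curvature is $\cO(s^{-2})$. Pulling back by
the exponential map, we see that the interior Schauder estimates hold at scale
$s$ with constants $\lesssim1$.

Direct integration gives the following convolution estimates on $\R^3$:
\begin{equation}\label{conv}
r^{-1}*(w\ell^{-2})\lesssim w,\qquad
r^{-2}*(w\ell^{-2})\lesssim w\ell^{-1},\qquad
r^{-2}*(ws^{-2})\lesssim w\ell s^{-2}.
\end{equation}
Near $0$ and infinity these are the usual estimates for powers of $r$. Near
the ring, one sums over the $O(\log k)$ shells on which $\sigma$ is comparable
to a power of $2$. On each shell $\sigma^{-2}$ has bounded integral per unit
length of the ring.

\begin{prop}\label{ghlin}
Let $\psi$ be a compactly supported invariant $C^{0,\alpha}$ symmetric
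$2$-tensor for $g_V$. Then
$\bigl|\int\ip{\psi,o}d\nu\bigr|\lesssim\eps^{-1}\|\psi\|'_\delta$. If this
integral vanishes, there is an invariant solution of $Lh=\psi$, depending
linearly on $\psi$ and not on $\delta$, with
$\|h\|_\delta\lesssim\|\psi\|'_\delta$.
\end{prop}
\begin{proof}
The first statement follows from Proposition~\ref{o}(i), since
$\int_{r\leq2}\sigma^{-3}d\nu\lesssim\eps^{-1}$. For the second, suppose that
$\|\psi\|'_\delta=1$ and $\int\ip{\psi,o}d\nu=0$.

Around each centre take a geodesic ball of radius $\eps(\log k)^{-C}$, with
$C$ so large that the rescaled metric is nearly Euclidean. Solve the Dirichlet
problem for $L$ on these balls, cut off the solution, and subtract its image
under $L$ from $\psi$. This preserves orthogonality to $o$, since $Lo=0$. We
may therefore assume that $\psi$ vanishes on the \emph{cores}
$\{\xi\leq\xi_0\}$, where $\eps\lesssim\xi_0\leq\eps$. Outside the cores,
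$V\lesssim(1+r)^{-1}$ and $|\nabla\log V|\lesssim1/\sigma$.

The trace part $fg_V$ of $\psi$ is dealt with by $N(Vf)\,g_V$, and
$|N(Vf)|\lesssim w$ by~\eqref{conv}. Let $\psi^a$ be the remaining components.
We solve the three equations~\eqref{poisson} in turn for each of them.

\smallskip\noindent\emph{The first equation.}
Put $q^a=\nabla\log V\cdot\psi^a$ and $u^a=N(\divg\psi^a+q^a)$. Rotations in
$\Gamma$ act on the index $a$ as they do on $\R^3$, and $\Gamma$ contains the
half-turn about the axis through $p_j$. Hence the vector $u(p_j)$ equals
$u_*p_j$ for a number $u_*$ independent of $j$. Averaging $p_j\cdot u(p_j)$
over $j$, and summing over repeated indices, we get
\begin{equation}\label{ustar}
4\pi u_*=\int(f_aq^a-\psi^a\cdot\nabla f_a)\,d^3x
=-\int V\psi^a\cdot\nabla(f_a/V)\,d^3x=0,
\end{equation}
by Proposition~\ref{o}(ii). So $u$ vanishes at every centre.

We claim that $|u|\lesssim w\ell s^{-2}$ outside the cores. By~\eqref{conv},
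only the part of $q$ in $\{\rho\leq\frac14\}$ needs attention. There we have
only $|q|\lesssim\sigma^{-3}$, and we need a cancellation. Let $\Lambda_j$ be
the part of $\{\rho\leq\frac14\}$ nearest to $p_j$. By symmetry,
$\int_{\Lambda_j}q\,d^3x=mp_j$ for a number $m$. The region $\rho\geq\frac14$
contributes $\cO(1)$ to the last integral in~\eqref{ustar}. On $\Lambda_j$ its
integrand is
\begin{equation*}
V\psi^a\cdot\nabla x^a-\psi^a\cdot\nabla\partial_aZ+q^a\partial_aZ ,
\end{equation*}
and by~\eqref{gradZ} this differs from $z\,p_j\cdot q$ by $\lesssim\sigma^{-2}$.
Thus~\eqref{ustar} gives $|kzm|\lesssim1$, that is, $|m|\lesssim\eps$.

Replacing $q$ on each $\Lambda_j$ by the point mass $mp_j$ at $p_j$ gives a
potential $\lesssim V$. For $x'\in\Lambda_j$,
\begin{equation*}
\Bigl|\frac1{|x-x'|}-\frac1{|x-p_j|}\Bigr|
\leq C\sigma(x')\Bigl(\frac1{|x-x'|^2}+\frac1{|x-p_j|^2}\Bigr).
\end{equation*}
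Since $\int_{\Lambda_j}\sigma^{-2}d^3x\lesssim\eps$, the error made in this
replacement is $\lesssim1/\sigma$ outside the cores. The claim follows.
Inside a core $u$ is harmonic and vanishes at the centre, so
$|u|\lesssim\xi/\eps^2$ there.

\smallskip\noindent\emph{The second equation.}
Put $A^a=N(V\psi^a-2u^a\nabla V)$. The source is $\lesssim w\ell^{-2}$ outside
the cores and $\lesssim1/(\eps\xi)$ inside them. Hence $|A|\lesssim w$.
Moreover $\nabla A$ decays at infinity and grows at most logarithmically at
the centres. The harmonic function $\divg A^a-Vu^a$ therefore has removable
singularities and tends to zero, so it vanishes.

\smallskip\noindent\emph{The third equation.}
Put $\chi^a=2N(\nabla V\cdot A^a)$. The source is
$\l	esssim\sigma^{-1}+\eps\xi^{-2}$ for $r\leq2$ and $\lesssim r^{-2-\delta}$ for
$r\geq2$. Outside the cores this gives $|\chi|\lesssim(1+r)^{-\delta}$ and
$|\nabla\chi|\lesssim(1+r)^{-1-\delta}$, while inside them
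$|\nabla\chi|\lesssim\eps/\xi$.

By symmetry, the mean of the vector $\chi$ over the boundary of the $j$th core
is $c_*zp_j$, with $|c_*|\lesssim1$. The functions $f_a$ are harmonic away from
the centres, so Lemma~\ref{tri} applies to $\chi^a+c_*f_a$. It shows that
\begin{equation*}
\varphi^a=A^a+\nabla\frac{\chi^a+c_*f_a}V
=A^a+c_*\nabla x^a+\nabla\frac{\chi^a-c_*\partial_aZ}V
\end{equation*}
satisfies $P\varphi^a=V\psi^a$. For $\rho\geq\frac14$ the first expression
gives $|\varphi^a|\lesssim w$. For $\rho\leq\frac14$ we use the second.
By~\eqref{gradZ} and the choice of $c_*$, we have
$|\chi-c_*\nabla Z|\lesssim\sigma$ outside the cores, and
$\lesssim\eps(1+\log(\eps/\xi))$ inside them. Also
$|\nabla(\chi-c_*\nabla Z)|\lesssim V$ and $|\nabla V|\lesssim V^2/\sigma$.
Hence $|\varphi^a|\lesssim1$ outside the cores, and
$|\varphi^a|\lesssim1+\log(\eps/\xi)$ inside them.

\smallskip
We have obtained a solution of $Lh=\psi$ away from the $k$ fixed points, with
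at most logarithmic growth at them. Such singularities are removable in four
dimensions. Interior estimates, starting from the local $L^1$ norm in the
cores, now give $\|h\|_\delta\lesssim1$. Every step is linear, equivariant and
independent of $\delta$.
\end{proof}

\begin{prop}\label{other}
On Taub--NUT space, and on $S^4/\Z_{k-1}$ with curvature $\mu$, the equation
$(D^*D-2\mathring R)h=\psi$ has an invariant solution for every invariant
$\psi\in C^{0,\alpha}$ with compact support in the smooth part. The solution
depends linearly on $\psi$ and not on $\delta$, and
$\|h\|_\delta\leq C_\delta\|\psi\|'_\delta$.
\end{prop}
\begin{proof}
On Taub--NUT space, change the sign of $\theta$ if necessary and rescale, so
that the potential is $1+1/r$. Normalize $\|\psi\|'_\delta=1$ and repeat the
preceding proof. Now $u(0)=0$ because $\Gamma$ has no vector fixed by all its
rotations. Outside the core we find successively
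\begin{equation*}
|u|\leq Cr^{-1},\qquad |A|\leq Cr^{-\delta},\qquad
|\chi|+r|\nabla\chi|\leq Cr^{-\delta},
\end{equation*}
and we take $c_*=0$. The core is treated as before.

On the sphere, lift to $S^4$ and rescale to $\mu=1$. The operator is $D^*D+2$
on trace-free tensors and $D^*D-6$ on multiples of the metric. The eigenvalues
of $S^4$ on functions are $0,4,10,\ldots$, so it is invertible. Its Green
kernel is bounded by a constant times $\mathrm{dist}^{-2}$. In $\R^4$ we have
$|y|^{-2}*|y|^{-2-2\delta}=C_\delta|y|^{-2\delta}$, which gives the required
bound on $|h|$. The Schauder estimates give the rest.
\end{proof}

\section{Gluing}\label{glue}

From now on $\delta=\frac14$ unless another value is indicated, and we omit
it from the norms. For a metric $\tilde g=\hat g+h$ on $M$, let
$W^i=\tilde g^{ab}(\tilde\Gamma^i_{ab}-\hat\Gamma^i_{ab})$ be the DeTurck
vector field~\cite{DT}, and write
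\begin{equation*}
2\Ric(\tilde g)-6\mu\tilde g-\cL_W\tilde g=E+\hat Lh+Q(h).
\end{equation*}
Here $E=2(\Ric(\hat g)-3\mu\hat g)$, and $\hat L+6\mu$ is the Lichnerowicz
Laplacian of $\hat g$. The remainder $Q$ is a sum of contractions of
$h\otimes D^2h$, $Dh\otimes Dh$ and $\mathrm{Rm}\otimes h\otimes h$, with
coefficients depending smoothly on $h$. Lemma~\ref{defect},
formula~\eqref{conf} and the bound $w\leq\eps^{-1/4}$ give
\begin{equation}\label{EQ}
\|E\|'\lesssim\eps,\qquad
\|Q(h_1)-Q(h_2)\|'\lesssim\eps^{-1/4}(\|h_1\|+\|h_2\|)\,\|h_1-h_2\|,
\end{equation}
provided $\|h_1\|,\|h_2\|\leq\eps^{1/3}$. We regard $\tau$ as an invariant
tensor on $M$.

\begin{lemma}\label{param}
There are a linear operator $\cR$ and a linear functional $F$ on invariant
symmetric $2$-tensors on $M$ such that
\begin{equation*}
\|\cR\psi\|+\eps|F(\psi)|\lesssim\|\psi\|',\qquad
\|\hat L\cR\psi-\psi+F(\psi)\tau\|'\lesssim\eps^{1/32}\|\psi\|'.
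\end{equation*}
\end{lemma}
\begin{proof}
Let $\|\psi\|'=1$. With radial cutoffs write $\psi=\psi_1+\psi_2+\psi_3$,
where the terms are supported in
\begin{equation*}
r\leq2\eps^{1/2},\qquad \eps^{1/2}\leq r\leq2\eps^{-1/2},\qquad
r\geq\eps^{-1/2}.
\end{equation*}
Regard them as tensors on Taub--NUT space, on $g_V$ and on the sphere
respectively, and put $F(\psi)=\int\ip{\psi_2,o}d\nu$. Let $h_1,h_2,h_3$ be
the solutions given by Propositions~\ref{ghlin} and~\ref{other} for the
sources $\psi_1$, $\psi_2-F(\psi)\tau$ and $\psi_3$. Since
$\|\tau\|'_\delta\lesssim\eps$, we have
$\|h_i\|_\delta\lesssim\|\psi_i\|'_\delta$ for each $\delta$. Define
$\cR\psi=\sum\beta_ih_i$, where the radial cutoffs $\beta_i$ equal $1$ on
\begin{equation*}
r\leq\eps^{1/4},\qquad \eps^{3/4}\leq r\leq\eps^{-3/4},\qquad
r\geq\eps^{-1/4},
\end{equation*}
and fall to zero as $r$ changes by a further factor of $2$.

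On the support of $\beta_i$, the operator $\hat L$ differs from the $i$th
model operator by an operator of norm $\lesssim\eps^{1/4}$. This follows from
the comparisons in section~\ref{rev}, together with
$\Omega-1=\cO(\eps(1+r))$ and $\mu s^2\lesssim\eps(1+r)$ when $i=1,2$.

It remains to bound the commutators with the $\beta_i$, and for this we change
the exponent $\delta$. The supports of the $\psi_i$ give
\begin{equation*}
\|\psi_1\|'_{3/8}+\|\psi_3\|'_{1/8}\lesssim\eps^{1/16},\qquad
\|\psi_2\|'_{1/8}+\|\psi_2\|'_{3/8}\lesssim\eps^{-1/16}.
\end{equation*}
So where $d\beta_1\neq0$, the local $C^{2,\alpha}$ norm of $h_1$ is
$\lesssim\eps^{1/16}r^{-3/8}\lesssim\eps^{1/32}w$. The same bound
$\eps^{1/32}w$ holds for $h_2$ at $r\sim\eps^{3/4}$ and for $h_3$ at
$r\sim\eps^{-1/4}$, using $\delta=\frac18$. It holds for $h_2$ at
$r\sim\eps^{-3/4}$, using $\delta=\frac38$.
\end{proof}

\begin{prop}\label{solve}
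For $k$ large and each $\mu\in[\eps/2,2\eps]$, there are a smooth invariant
metric $\tilde g=\hat g+h$ on $M$ and a number $F$, depending continuously on
$\mu$, such that
\begin{equation}\label{eq}
2\Ric(\tilde g)-6\mu\tilde g=\cL_W\tilde g-F\tau,\qquad \|h\|\lesssim\eps .
\end{equation}
\end{prop}
\begin{proof}
By~\eqref{EQ} and Lemma~\ref{param}, the map
\begin{equation*}
\psi\mapsto-E-\bigl(\hat L\cR\psi-\psi+F(\psi)\tau\bigr)-Q(\cR\psi)
\end{equation*}
is a contraction of the ball $\|\psi\|'\leq\eps^{1/2}$, and its fixed point
satisfies $\|\psi\|'\lesssim\eps$. Then $h=\cR\psi$ and $F=F(\psi)$
solve~\eqref{eq}. This is a quasilinear elliptic system with smooth data, so
$h$ is smooth.

For continuity, fix $k$ and let $\mu_i\to\mu$. Identify the manifolds by
radial diffeomorphisms of the spherical part which tend smoothly to the
identity. The fixed points are bounded in $C^{0,\alpha}$, so they subconverge
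uniformly. The operator $\cR$ is built from cutoffs and fixed Green operators,
so their images converge uniformly, and hence in $C^2$. The limit is therefore
the unique fixed point for $\mu$, and the values of $F$ converge.
\end{proof}

\section{The balancing condition}\label{bal}

Lemma~\ref{param} gives only $|F|\lesssim1$. Pairing~\eqref{eq} directly with
$o$ does not determine the sign of $F$, because $o$ is large near the ring and
our bound on the contribution of $Q(h)$ is as large as the main terms. We
avoid this loss by using the Bianchi identity twice.

In this section, the notation $\cO$ for a tensor involving $h$ refers only to
those derivatives which $\|h\|$ controls. Thus $h=\cO(\eps w)$ and
$W=\cO(\eps w/s)$.

\begin{lemma}\label{Wsmall}
On $\{\rho\leq\frac14\}$ we have $|W|\lesssim\eps+|F|$.
\end{lemma}
\begin{proof}
Apply the Bianchi operator $\divg_{\tilde g}-\frac12d\tr_{\tilde g}$
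to~\eqref{eq}. With all operators referring to $\tilde g$, we get
\begin{equation}\label{bianchi}
-D^*DW+\Ric(W)=F\,(\divg_{\tilde g}\tau-\tfrac12d\tr\tau).
\end{equation}
On the given region $\tilde g=g_V+\cO(\eps)$, so
$|\Ric|\lesssim\eps\sigma^{-2}$. The right-hand side is
$\lesssim|F|\sigma^{-2}$, since $\sigma\leq2\eps$ on the support of $\tau$.
Let $\bar W$ be the maximum of $|W|$ on the region. By Kato's inequality,
\begin{equation*}
-\Delta_{\tilde g}|W|\lesssim(\eps\bar W+|F|)\,\sigma^{-2}
\end{equation*}
in the weak sense.

Let $f$ be $(\rho^2+\eps^2)^{-1}$, cut off between $\rho=\frac14$ and
$\rho=\frac12$, and put $\Theta=N(Vf)\geq0$. Then $-\Delta_{g_V}\Theta=f$, and
$\Theta=\cO(1)$ by~\eqref{conv} and the Schauder estimates. Consequently
$-\Delta_{\tilde g}\Theta\geq f/2$ on the region. On its boundary
$|W|\lesssim\eps$. The maximum principle, with a multiple of $\Theta$ as
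barrier, gives $\bar W\lesssim\eps+\eps\bar W+|F|$.
\end{proof}

\begin{prop}\label{force}
$F=8\pi(\eps-\mu)+\cO(\eps^{3/2})$.
\end{prop}
\begin{proof}
We work on one half of $M$ with the metric
\begin{equation*}
g=\Omega^2\tilde g=g_\eps+h',\qquad h'=\Omega^2h=\cO(\eps w).
\end{equation*}
Let $G=\Ric-\frac12\scal g$ be its Einstein tensor, and let $Y$ be the
gradient of $Z_\eps$ with respect to $g_\eps$. Put $R=\eps^{-1/2}$, and let
$\beta$ be a radial cutoff equal to $1$ for $r\leq R$ and to $0$ for
$r\geq2R$. We evaluate in two ways the integral
\begin{equation*}
I(g)=\int\beta\,\ip{G,e}\,d\nu,\qquad e=\tfrac12(\cL_Yg-g).
\end{equation*}
For $r\geq2$ we shall use that $s^2$ is comparable to $r$, and that $d\nu$ is
comparable to $r\,dr$ after integration over the angles.

\smallskip\noindent\emph{Using the equation.}
We have $\ip{G,e}=\ip{\Ric,\bar e}$, where $\bar e=e-\frac12(\tr e)g$. Put
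$\eta=\eps+\eps/\ell$. Since $e=o_\eps+\frac12(\cL_Yh'-h')$, and $o$ is
trace-free and divergence-free for $g_V$, the comparisons of
section~\ref{rev} give
\begin{equation}\label{ebar}
|\bar e-o|\lesssim\eta,\qquad |\divg_g\bar e|\lesssim\eta/s,\qquad
|S(g)-2\mu o|\lesssim\eps\eta
\end{equation}
for $r\leq2R$. (For $r\leq\eps$ we have $\eta\geq\frac12$, and these are just
the crude bounds.) By~\eqref{conf} and~\eqref{eq},
\begin{equation*}
\Ric(g)=-\tfrac12F\tau-S(g)+\tfrac12\cL_W(\Omega^{-2}g).
\end{equation*}
We pair each term with $\beta\bar e$.

Since $\int|\tau|d\nu\lesssim\eps$ and $\eta\lesssim1$, the first term gives
$-\frac12F+\cO(\eps|F|)$.

For the second, note that $\int_{r\leq2R}\eta(|o|+\eta)d\nu$ and
$\int_{r\geq R}|o|^2d\nu$ are both $\lesssim\eps$. Replacing the norm and
measure of $g$ by those of $g_V$ changes $\int\beta|o|^2d\nu$ by $\cO(\eps)$.
By Proposition~\ref{o}(iii), this term gives $-4\pi\mu+\cO(\eps^2)$.

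After integration by parts, the third term is bounded by a constant times
\begin{equation*}
\int_{r\leq2R}|W|\,\bigl(|\divg_g\bar e|+(|d\beta|+|d\Omega|)\,|\bar e|\bigr)d\nu .
\end{equation*}
By Lemma~\ref{Wsmall}, the region $\rho\leq\frac14$ contributes
$\lesssim\eps(\eps+|F|)$. Elsewhere we use $|W|\lesssim\eps w/s$. The rest of
$\{r\leq2\}$ contributes
$\lesssim\eps^2\int(r+\eps)^{-13/4}d\nu\lesssim\eps^{7/4}$, and the region
$r\geq2$ contributes $\lesssim\eps^2R^{3/4}=\eps^{13/8}$. Altogether
\begin{equation}\label{first}
I(g)=-\tfrac12F-4\pi\mu+\cO(\eps|F|+\eps^{3/2}).
\end{equation}

\smallskip\noindent\emph{Using the Bianchi identity.}
For every metric $g$, the tensor $G$ is divergence-free and has trace
$-\scal$. Hence
\begin{equation}\label{poh}
I(g)=\frac12\int\beta\scal\,d\nu-\int G(Y,D\beta)\,d\nu .
\end{equation}
This expression has no large coefficient near the ring, and
$|Y|\,|d\beta|\lesssim1$. We expand it about $g_\eps$, keeping $Y$ and $\beta$
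fixed. By Lemma~\ref{defect}, $I(g_\eps)=-4\pi\eps+\cO(\eps^2)$. The terms of
order at least two in $h'$ are
\begin{equation*}
\lesssim\int_{r\leq2R}\eps^2w^2s^{-2}d\nu\lesssim\eps^2R^{1/2}=\eps^{7/4}.
\end{equation*}

For the linear term, take a radial cutoff $\zeta$ supported in
$R/2\leq r\leq4R$ and equal to $1$ near the support of $d\beta$. By~\eqref{poh}
and the first variation of the total scalar curvature, the derivative of $I$
in the direction $(1-\zeta)h'$ is
\begin{equation*}
-\frac12\int\beta\,\ip{G(g_\eps),(1-\zeta)h'}\,d\nu=\cO(\eps^2),
\end{equation*}
where we used Lemma~\ref{defect}. In the direction $\zeta h'$ we return to the
definition of $I$. The metric $g_\eps$ is Ricci-flat on the support of
$\zeta$, so the derivative is $\int\beta\ip{G'(\zeta h'),o_\eps}d\nu$, where
$G'$ is the linearized Einstein tensor. This is
\begin{equation*}
\lesssim\eps R^{-5/4}\cdot R^{-2}\cdot R^2=\eps^{13/8}.
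\end{equation*}
Thus $I(g)=-4\pi\eps+\cO(\eps^{3/2})$, and comparison with~\eqref{first}
proves the proposition.
\end{proof}

\section{The Einstein metrics}\label{fin}

When $F=0$, equation~\eqref{eq} says that $\tilde g$ is a Ricci soliton with
vector field $-W$. The symmetries force it to be Einstein.

\begin{prop}\label{gauge}
If $k$ is large and $F=0$, then $W=0$.
\end{prop}
\begin{proof}
Recall that for $f\geq0$ and compactly supported $u$ on $\R^3$,
\begin{equation*}
\int fu^2\,d^3x\leq\sup(Nf)\int|\nabla u|^2d^3x .
\end{equation*}
This follows on multiplying $-\Delta Nf=f$ by $u^2/Nf$ and integrating by
parts. For a circle-invariant function $u$ on $(M,\tilde g)$, the densities
$u^2d\nu$ and $|du|^2d\nu$ are uniformly comparable to $Hu^2d^3x$ and
$|\nabla u|^2d^3x$. We apply the inequality, after cutting $u$ off at
$r\sim1/(8\eps)$, with two choices of $f$. If $f=Hws^{-2}$ then
$Nf\lesssim\eps^{-1/4}$. If $f$ is $H$ times the indicator function of
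$\{r\leq t\}$, with $t\geq2$, then $Nf\leq Ct$. Writing
$\mathcal E(u)=\int_M(|du|^2+\eps u^2)d\nu$, we obtain
\begin{equation}\label{hardy}
\int_M\eps ws^{-2}u^2d\nu\lesssim\eps^{3/4}\mathcal E(u),\qquad
\int_{r\leq t}u^2d\nu\leq Ct\,\mathcal E(u).
\end{equation}

By~\eqref{bianchi}, $\int|DW|^2=\int\Ric(W,W)$, and by~\eqref{eq},
$|\Ric-3\mu\tilde g|\lesssim\eps ws^{-2}$. The first inequality
in~\eqref{hardy}, with $u=|W|$, therefore gives
\begin{equation}\label{rayleigh}
\int_M|DW|^2\leq(3+\eps^{1/2})\,\mu\int_M|W|^2 .
\end{equation}

Suppose that $W\neq0$ for a sequence $k\to\infty$. Rescale so that $\mu=1$,
and normalize $W$ to have mean square $1$. Outside two shrinking polar caps,
$W$ lifts to $S^4$, and the lifted metrics converge in $C^2_{\mathrm{loc}}$ to
the round metric. The second inequality in~\eqref{hardy}, with $t$ a small
multiple of $1/\eps$, shows that $|W|^2$ does not concentrate at the poles.
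By~\eqref{rayleigh} and Rellich's theorem, a subsequence converges to a nonzero
vector field $W_\infty$ with
\begin{equation*}
\int_{S^4}|DW_\infty|^2\leq3\int_{S^4}|W_\infty|^2 .
\end{equation*}
It lies in $H^1(S^4)$, as points have zero capacity.

On vector fields on $S^4$, the operator $D^*D$ has eigenvalue $1$ on gradients
of linear functions, eigenvalue $3$ on Killing fields, and no other eigenvalue
below $7$. Now $W_\infty$ is invariant under the Hopf circle, the reflection
in the equator, and the lifts of all symmetries of the unit circle in $\R^3$.
The same is true of its projections to the eigenspaces. The only Hopf-invariant
linear functions are multiples of the height, which is odd under the
reflection. The Hopf-invariant Killing fields form
$\mathfrak u(1)\oplus\mathfrak{su}(2)$. The first summand is negated by the
lifts of reflections, and the second contains no nonzero element fixed by all
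the lifted rotations. So both projections vanish, and the Rayleigh quotient of
$W_\infty$ is at least $7$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{main}}]
Let $k$ be large. By Proposition~\ref{force}, the number $F$ is positive at
$\mu=\eps/2$ and negative at $\mu=2\eps$. By Proposition~\ref{solve} it
vanishes for some $\mu$ in between. Proposition~\ref{gauge} then gives
$\Ric(\tilde g)=3\mu\tilde g$, so $g_k=\mu\tilde g$ satisfies
$\Ric(g_k)=3g_k$.

We next identify $M$. The circle acts freely except at $2k+2$ fixed points,
and the orbit space is $S^3$. The Euler number of the circle bundle is $+1$
around $k+1$ of these points and $-1$ around the others. These data determine
the bundle over the complement of small balls, and hence the manifold
(cf.~\cite{CL}). The same data arise from an equivariant connected sum, at
fixed points, of $k$ copies of $S^2\times S^2$ with the diagonal rotation.
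Hence $M$ is diffeomorphic to $M_k$.

We have $|h|\lesssim\eps^{3/4}$ everywhere, so $g_k$ and $\mu\hat g$ are
bi-Lipschitz equivalent with constant tending to $1$. Outside the two regions
$\{r\leq2\eps^{-3/4}\}$, the metric $\mu\hat g$ is that of the unit
$S^4/\Z_{k-1}$ with two polar caps of radius $O(\eps^{1/8})$ removed. Each of
the two regions has diameter $\lesssim\eps^{1/8}$ for $\mu\hat g$, and volume
$O(\mu^2\cdot\eps\cdot\eps^{-3/2})=O(\eps^{3/2})$. It follows that
$\diam(g_k)\to\pi$ and $k\Vol(g_k)\to\Vol(S^4)=8\pi^2/3$. It also follows that
$(M,g_k)$ has the same limit as $S^4/\Z_{k-1}$. This limit is the quotient of
$S^4$ by the Hopf circle, which is the suspension in (ii).

Finally, Cheng's comparison theorem~\cite{Ch} bounds $\lambda_1(g_k)$ above by
the first Dirichlet eigenvalue of a ball of radius $\frac12\diam(g_k)$ in
$S^4$. This tends to the value $4$ for the hemisphere, and $\lambda_1\geq4$ by
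Lichnerowicz's theorem.
\end{proof}

The collapse in part (ii) is what allows the construction to escape the
obstruction of~\cite{Oz1}, which concerns sequences converging to a fixed
orbifold. For a fixed $k$ our bubble is not Ricci-flat, and its size is
determined by Proposition~\ref{force}, so it cannot be shrunk to a point. We do
not know whether the diameter can approach $\pi$ along non-round Einstein
$4$-manifolds whose volume is bounded below.

\end{document}
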